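# Zero biasing shifts the temperature: optimal Gaussian universality for maxima

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a random vector $W\in\mathbb R^d$ be coupled to its zero-bias transform within distance $\delta$ in the sup norm, and let $Z$ be Gaussian with the same covariance. We prove that the free energy of $Z$ at any temperature $T\ge24\delta$ lies between the free energies of $W$ at temperatures $T\pm6\delta$. The statement involves neither the dimension nor the covariance. It gives $|E\max_jW_j-E\max_jZ_j|\le30\delta\log d$, which is optimal up to the constant. We also prove a Wasserstein bound for the law of the maximum.

As applications, suprema of empirical processes over all bounded VC-type classes converge at the Komlós–Major–Tusnády rate $(\log n)/\sqrt n$. The spin-glass formulas for Max-Cut and Max-$K$-SAT hold with a bounded remainder.

## 1. Introduction

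Döbler [13] constructs general distributional transformations. His purpose, explained in his Section 3, is that a close coupling of a variable with its transform should bound the distance to the fixed point of the transformation. The model case is the zero-bias transformation of Goldstein and Reinert [20], defined by $E\,Wf(W)=\operatorname{Var}(W)\,Ef'(W^*)$. For it, the mean central limit theorem
$$d_{\mathcal W}(W,Z)\le2E|W-W^*|$$
holds (see [19]), where $d_{\mathcal W}$ is the Wasserstein-1 distance. This bound is linear in the size of the coupling and needs no lower bound on the variance.

We prove bounds with these two features for the maximum of arbitrarily many, arbitrarily correlated coordinates.

### 1.1 Previous results

Let $W=n^{-1/2}\sum_{i\le n}X_i$, where the $X_i$ are independent and centered, with coordinates bounded by 1.

**Expected maxima.** The Lindeberg method bounds $|E\max W_j-E\max Z_j|$ by $Cn^{-1/6}(\log d)^{2/3}$ (Chatterjee [5]; see also Carmona and Hu [4]). For Bernoulli processes, Talagrand's interpolation [25] gives $Cn^{-1/4}(\log d)^{3/4}$. Comparisons of this type underlie the Max-Cut formula of Dembo, Montanari and Sen [12], with remainder $o(\sqrt c)$ at degree $c$. They also underlie Panchenko's Max-$K$-SAT formula [23], with remainder $O(\alpha^{1/3})$ at clause density $\alpha$.

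**Rectangle probabilities.** Assume that the variances are bounded below. In the theory of Chernozhukov, Chetverikov and Kato [7, 8], the general error bound was until recently $(\log^5(dn)/n)^{1/4}$ [9]. Rates near $n^{-1/2}$ were obtained under nondegeneracy assumptions in [11, 15]; see also [1]. Unrestricted covariances were treated in 2026 by Gao and Zhang [16], at rate $n^{-1/3}$. Rates $n^{-1/2}$ up to logarithms followed in work of Lopes and Masini [22] and of Chernozhukov, Chetverikov, Kato and Koike [10].

The rectangle distance can be of order $(\log^3d/n)^{1/2}$ [14, Proposition 1.1]. Bounds for it therefore carry a higher power of $\log d$ than the bounds below, and they are uninformative when $\log d\gg n^{1/3}$. In sparse random optimization problems, $\log d$ is proportional to $n$.

We show that the optimal order for expected maxima is $n^{-1/2}\log d$, throughout the range $\log d\lesssim n$ and with no assumption on variances or correlations.

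### 1.2 Main theorems

Throughout, $\|\cdot\|$ is the sup norm, $\partial_v$ is the derivative in direction $v$, and $C$ denotes absolute constants. The vector $W\in\mathbb R^d$ is centered with covariance $\Sigma$, possibly singular, and $Z\sim N(0,\Sigma)$.

**Definition.** A *zero-bias coupling of size $\delta>0$* is a triple $(W,W^*,V)$ of random vectors such that $V$ is square integrable and independent of $W$, $\|W-W^*\|\le\delta$ almost surely, and
$$E\,W\cdot\nabla f(W)=E\,\partial_V^2f(W^*)\tag{1}$$
for every $f\in C^2(\mathbb R^d)$ with bounded second derivatives.

Taking $f$ quadratic gives $EVV^{\mathsf T}=\Sigma$. For $d=1$ and constant $V$, this is the usual notion. Section 2 shows that such a coupling exists for a sum of independent vectors if each coordinate of each summand lies in an interval of length $\delta$. It also constructs one for random matchings.

Fix $h\in\mathbb R^d$ and a probability vector $\mu$ with positive entries. Put
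$$S_T(x)=T\log\sum_j\mu_je^{x_j/T},\qquad F_W(T)=E\,S_T(h+W),\qquad M_W=\max_j(h_j+W_j),$$
and define $F_Z$ and $M_Z$ in the same way.

**Theorem 1.** *If $W$ has a zero-bias coupling of size $\delta$, then for every $T\ge24\delta$,*
$$F_W(T+6\delta)\le F_Z(T)\le F_W(T-6\delta).\tag{2}$$
*In particular,*
$$|EM_W-EM_Z|\le30\,\delta\log d.\tag{3}$$

**Theorem 2.** *Under the same hypothesis, with $\sigma^2=\max_j\Sigma_{jj}$,*
$$d_{\mathcal W}(M_W,M_Z)\le C\delta\bigl(\log d+\log(2+\sigma/\delta)\bigr).$$

For the normalized sums of Section 1.1, Theorem 2 gives $C\log(2dn)/\sqrt n$.

**Optimality.** Let $d=2^k$ and $n\ge k$, and let $\epsilon_i$ be independent signs. Take $h=0$ and
$$W_\tau=n^{-1/2}\Bigl(\sum_{i\le k}\tau_i\epsilon_i+\sum_{k<i\le n}\epsilon_i\Bigr),\qquad\tau\in\{\pm1\}^k.$$
All variances equal 1, we may take $\delta=2/\sqrt n$, and
$$EM_W-EM_Z=(1-\sqrt{2/\pi})\,k/\sqrt n\ge\tfrac17\delta\log d.$$
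So (3) is optimal up to the constant, and so is Theorem 2 when $d$ is at least a fixed power of $n$. We do not know whether the term $\log(2+\sigma/\delta)$ can be removed for smaller $d$.

### 1.3 Consequences

The Lindeberg method gives the case $p=3$ of the next bound. To reach larger $p$, it requires matching higher moments.

**Corollary 3 (unbounded summands).** *Let $W=\sum_i\xi_i$ with independent centered $\xi_i$. For every $p\ge2$,*
$$|EM_W-EM_Z|\le64\Bigl(\sum_iE\|\xi_i\|^p\Bigr)^{1/p}(\log2d)^{1-1/p}.$$

**Corollary 4 (empirical processes).** *Let $\mathcal F$ be a countable class of measurable $[0,1]$-valued functions. Suppose that, for some $A\ge e$ and $\nu\ge1$, its $L^2(Q)$ covering numbers at radius $r\in(0,1]$ are at most $(A/r)^\nu$ for all probability measures $Q$. Let $\mathbb G_n$ be the empirical process of $n$ i.i.d. samples from any law $P$, and let $\mathbb G$ be the $P$-Brownian bridge. Then*
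$$d_{\mathcal W}\Bigl(\sup_{\mathcal F}\mathbb G_nf,\ \sup_{\mathcal F}\mathbb Gf\Bigr)\le\frac{C\nu\log(An)}{\sqrt n}.$$

This is the rate that Komlós, Major and Tusnády [21] obtained for half-lines. In general it cannot come from a coupling of the whole process. For balls in $\mathbb R^k$, such couplings can be no better than order $n^{-1/(2k)}$ (Beck [2]).

For $\tau,\tau'\in\{\pm1\}^N$, write $\rho=\tau\cdot\tau'/N$. Let
$$\mathcal H(x)=(2N)^{-1/2}\sum_{a,b}g_{ab}x_ax_b,$$
with independent standard Gaussians $g_{ab}$. Let $\mathsf P_*=\lim N^{-1}E\max_\tau\mathcal H(\tau)\approx0.7632$ be the Sherrington–Kirkpatrick ground state energy.

**Corollary 5 (random optimization).**

(a) *Let $G_N$ be the multigraph on $N$ vertices with $\lfloor cN/2\rfloor$ edges whose endpoints are i.i.d. uniform, or the $c$-regular configuration model. For every fixed $c$,*
$$\limsup_{N\to\infty}\Bigl|\frac{E\operatorname{MaxCut}(G_N)}N-\frac c4-\mathsf P_*\sqrt{\frac c4}\Bigr|\le C.$$

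(b) *Take $\alpha N$ independent clauses on $N$ variables, each consisting of $K$ i.i.d. uniform literals. Let $\mathrm{OPT}$ be the largest number of clauses that can be satisfied simultaneously. Let $\mathcal H_K$ be the centered Gaussian process on $\{\pm1\}^N$ with covariance $N((1+\rho)^K-1)$. For all $N,K,\alpha$,*
$$\Bigl|\frac{E\,\mathrm{OPT}}N-\alpha(1-2^{-K})-\frac{\sqrt\alpha}{2^K}\,\frac{E\max\mathcal H_K}N\Bigr|\le21.$$

### 1.4 The idea

We use the standard Gaussian interpolation and soft maximum, as in [5, 25]. Two further ingredients make the estimate sharp.

First, Gaussian averages of Gibbs weights are log-concave, by Prékopa's theorem. Since they also sum to one, the third derivative of the averaged free energy is bounded by their Fisher information.

Second, a nonlinear change of variables shifts the temperature by $\varepsilon$ and adds a drift of order $\varepsilon$ times the same Fisher information. For $\varepsilon>0$ it is an infimal convolution with a soft maximum, in the spirit of the theory of viscosity solutions. Once $|\varepsilon|\ge6\delta$, the drift dominates the error in Stein's identity and the interpolation becomes monotone.

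## 2. Two zero-bias couplings

These are vector versions of the exchangeable-pair construction in [20]. For scalar statistics of permutations and matchings, see [18, 17]. In both constructions, $U$ is uniform on $[0,1]$ and independent of everything else.

**Independent sums.** Let $W=\sum_{i\le n}\xi_i$ with independent centered summands, each coordinate of which lies in an interval of length $\delta$. Take independent copies $(\xi_i')$, $(\xi_i'')$ and an independent uniform index $\iota$. Put
$$V=\sqrt{n/2}\,(\xi'_\iota-\xi''_\iota),\qquad W^*=W-\xi_\iota+U\xi_\iota'+(1-U)\xi''_\iota.$$
Then $V$ is independent of $W$, and $\|W-W^*\|\le\delta$. With $W^{(i)}=W-\xi_i$,
$$E\,\xi_i\cdot\nabla f(W)=\tfrac12E(\xi_i'-\xi_i'')\cdot\bigl(\nabla f(W^{(i)}+\xi_i')-\nabla f(W^{(i)}+\xi_i'')\bigr).$$
Write the difference as an integral along the segment and sum over $i$. This gives (1).

**Matchings.** Let $n\ge4$ be even, and attach a vector $a(ij)\in[0,1]^d$ to each unordered pair in $\{1,\dots,n\}$. For a perfect matching $\mathcal M$, let $w(\mathcal M)$ be $\sum_{ij\in\mathcal M}a(ij)$ minus its mean under the uniform law. Put $W=w(\mathcal M_0)$, with $\mathcal M_0$ uniform.

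Independently, choose distinct points $i,j,k,l$ uniformly. If $ij\notin\mathcal M_0$, perform the *switch* that replaces the edges $ii',jj'$ by $ij,i'j'$. Then insert $kl$ in the same way, and call the result $\mathcal M$. By symmetry, given $(i,j,k,l)$, the matching $\mathcal M$ is uniform among those containing $ij$ and $kl$. Let $\mathcal M'$ be obtained by replacing these two edges by $ik,jl$.

The pair $(\mathcal M,\mathcal M')$ is exchangeable, with uniform marginals. Put
$$D=w(\mathcal M)-w(\mathcal M')=a(ij)+a(kl)-a(ik)-a(jl).$$
Given $\mathcal M$, each of $ij,kl$ is a uniform edge and each of $ik,jl$ is a uniform non-edge. Since $ED=0$, it follows that
$$E[D\mid\mathcal M]=\lambda w(\mathcal M),\qquad\lambda=\frac4n+\frac4{n(n-2)}.$$
By exchangeability,
$$E\,W\cdot\nabla f(W)=\frac1{2\lambda}E\,D\cdot\bigl(\nabla f(w(\mathcal M))-\nabla f(w(\mathcal M'))\bigr).$$
So (1) holds with $V=D/\sqrt{2\lambda}$ and $W^*=Uw(\mathcal M)+(1-U)w(\mathcal M')$. The vector $V$ depends only on $(i,j,k,l)$, so it is independent of $W$. We made at most three switches, and each changes $w$ by at most 2 in the sup norm. The coupling therefore has size 6.

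## 3. Log-concave families

**Lemma 6.** *Let $p_\omega=e^{\ell_\omega}$ be functions on $\mathbb R^d$, indexed by a $\sigma$-finite measure space, with $\int p_\omega(y)\,d\omega=1$ for all $y$. Suppose that each $\ell_\omega$ is $C^2$ and that, for all $u$,*
$$|\partial_u\ell_\omega|\le a\|u\|,\qquad0\le-\partial_u^2\ell_\omega\le b^2\|u\|^2.$$
*Define the Fisher information $I_y(v)=\int p_\omega(y)\,(\partial_v\ell_\omega(y))^2\,d\omega$. Then:*

1. $\int p_\omega|\partial_v^2\ell_\omega|\,d\omega=I_y(v)$ *and* $\int|\partial_v^2p_\omega|\,d\omega\le2I_y(v)$.
2. $I_{y+u}(v)\le e^{(a+2b)\|u\|}I_y(v)$.
3. *For $t\ge0$, the functions $y\mapsto Ep_\omega(y+\sqrt tZ)$ satisfy the same hypotheses, with the same $a$ and $b$.*

*Proof.* The bounds on the derivatives justify differentiation under all the integrals. We drop the index $\omega$.

(1) We have $\partial_v^2p=p(\partial_v\ell)^2-p|\partial_v^2\ell|$, and the left side integrates to zero. Both claims follow.

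(2) Since $-\nabla^2\ell$ is positive semidefinite, $|\partial_u\partial_v\ell|\le b\|u\|\,|\partial_v^2\ell|^{1/2}$. By Cauchy–Schwarz and part (1),
$$|\partial_uI_y(v)|=\Bigl|\int p\,\partial_u\ell\,(\partial_v\ell)^2+2\int p\,\partial_v\ell\,\partial_u\partial_v\ell\Bigr|\le(a+2b)\|u\|\,I_y(v).$$
Now apply Grönwall's inequality along the segment.

(3) Write $Z=\Sigma^{1/2}g$, where $g$ has the standard Gaussian density $\phi$. The function $(y,g)\mapsto p(y+\sqrt t\,\Sigma^{1/2}g)\phi(g)$ is log-concave. Marginals of log-concave functions are log-concave (Prékopa [24]), so $\tilde\ell(y)=\log Ep(y+\sqrt tZ)$ is concave.

Let $\tilde E$ denote expectation under the law of $Z$ reweighted by $p(y+\sqrt tZ)$. Then
$$\partial_u\tilde\ell=\tilde E\,\partial_u\ell,\qquad\partial_u^2\tilde\ell=\tilde E\,\partial_u^2\ell+\widetilde{\operatorname{Var}}(\partial_u\ell)\ge-b^2\|u\|^2.$$
The normalization is preserved by Fubini's theorem. ∎

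## 4. Proof of Theorem 1

### 4.1 The averaged free energy

Fix $T\ge24\delta$. Let $\pi_j(y)=\partial_jS_T(y)=\mu_je^{(y_j-S_T(y))/T}$ be the Gibbs weights. For $t\in[0,1]$, put
$$\Phi_t(y)=ES_T(y+\sqrt tZ),\qquad p_j=\partial_j\Phi_t=E\pi_j(y+\sqrt tZ),\qquad\ell_j=\log p_j.$$
We usually suppress $t$. All derivatives of $S_T$ of positive order are bounded, so these functions are smooth. Both $\Phi_t$ and $p_j$ solve the heat equation $\partial_tf=\frac12E_V\partial_V^2f$, where $E_V$ averages over $V$ at a fixed point.

We have
$$\partial_u\log\pi_j=\frac{u_j-\pi\cdot u}T,\qquad-\partial_u^2\log\pi_j=\frac{\operatorname{Var}_\pi(u)}{T^2}.$$
So Lemma 6 applies to $(\pi_j)$, and hence to $(p_j)$, with $a=2/T$ and $b=1/T$. From now on, $I_y$ denotes the Fisher information of $(p_j)$. Part (1) of the lemma gives the key estimate
$$|\partial_u\partial_v^2\Phi_t(y)|=\Bigl|\sum_ju_j\,\partial_v^2p_j\Bigr|\le2\|u\|\,I_y(v).$$
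If $\|y-y^*\|\le2\delta$, then part (2) and $8\delta/T\le1/3$ give
$$|\partial_v^2\Phi_t(y)-\partial_v^2\Phi_t(y^*)|\le4\delta\int_0^1e^{\theta/3}d\theta\;I_{y^*}(v)\le\tfrac{24}5\,\delta\,I_{y^*}(v).\tag{4}$$

Let $B$ be the Jacobian matrix of $\ell=(\ell_j)$, so that $(Bu)_j=\partial_u\ell_j$. Put $\langle u,v\rangle_p=\sum_jp_ju_jv_j$, with associated norm $|\cdot|_p$. Then
$$\langle u,Bv\rangle_p=\partial_u\partial_v\Phi_t,\qquad|Bv|_p^2=I_y(v),\qquad B\mathbf 1=0,\qquad\|Bu\|\le\tfrac2T\|u\|.$$
Moreover, $0\le\partial_u^2\Phi_t=T^{-1}E\operatorname{Var}_\pi(u)\le|u|_p^2/T$. So $B$ is self-adjoint for $\langle\cdot,\cdot\rangle_p$, with spectrum in $[0,1/T]$.

### 4.2 The change of variables

Let $|\varepsilon|\le T/4$. The map $y\mapsto\varepsilon\ell(y)$ is $\frac12$-Lipschitz in the sup norm. By the contraction principle, the equation
$$y+\varepsilon\bigl(\ell(y)-\log\mu\bigr)=x\tag{5}$$
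has a unique solution $y=Y_t(x)$, and $Y_t$ is 2-Lipschitz.

Put $R=(\mathrm{Id}+\varepsilon B)^{-1}$, evaluated at $y$. By the implicit function theorem, $Y$ is smooth in $(t,x,\varepsilon)$, and
$$\partial_vY=Rv,\quad\partial_tY=-\varepsilon R\,\partial_t\ell,\quad\partial_\varepsilon Y=-R(\ell-\log\mu),\quad\partial_v^2Y=-\varepsilon R\,\partial_{Rv}^2\ell.\tag{6}$$
The matrix $R$ commutes with $B$ and satisfies $\|Rz\|\le2\|z\|$. It is self-adjoint for $\langle\cdot,\cdot\rangle_p$, with eigenvalues at least $4/5$. Since $R\mathbf 1=\mathbf 1$,
$$p\cdot Rz=p\cdot z\quad\text{for all }z.\tag{7}$$

**Lemma 7.** *Let $\Psi_t=\Phi_t\circ Y_t$, and write $y=Y_t(x)$. Then:*

1. $\nabla\Psi_t(x)=p(y)$ *and* $\partial_t\Psi_t(x)=\frac12E_V\partial_V^2\Phi_t(y)$.
2. $\operatorname{sgn}(\varepsilon)\bigl(\partial_v^2\Phi_t(y)-\partial_v^2\Psi_t(x)\bigr)\ge\frac45|\varepsilon|\,I_y(v)$.
3. $\Psi_0=S_{T+\varepsilon}$ *and* $\operatorname{sgn}(\varepsilon)\bigl(\Psi_1(x)-\Phi_1(x)\bigr)\le0$.

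*Proof.* (1) By (6) and (7), $\partial_v\Psi_t=p\cdot Rv=p\cdot v$. Also, $p\cdot\partial_tY=-\varepsilon\sum_j\partial_tp_j=0$. Hence $\partial_t\Psi_t(x)=(\partial_t\Phi_t)(y)$.

(2) By part (1), $\partial_v^2\Psi_t=\langle v,BRv\rangle_p$. Since $\mathrm{Id}-R=\varepsilon RB$,
$$\partial_v^2\Phi_t(y)-\partial_v^2\Psi_t(x)=\varepsilon\langle Bv,RBv\rangle_p.$$
The inner product is at least $\frac45|Bv|_p^2=\frac45I_y(v)$.

(3) At $t=0$, equation (5) reads $x=\frac{T+\varepsilon}Ty-\frac\varepsilon TS_T(y)\mathbf 1$. Hence
$$S_{T+\varepsilon}(x)=\tfrac{T+\varepsilon}TS_T(y)-\tfrac\varepsilon TS_T(y)=S_T(y)=\Psi_0(x).$$
By (6) and (7), $\partial_\varepsilon\Psi_1=-\sum_jp_j\log(p_j/\mu_j)\le0$. Finally, $\Psi_1=\Phi_1$ at $\varepsilon=0$. ∎

### 4.3 The interpolation

Put
$$X_t=h+\sqrt{1-t}\,W,\quad X_t^*=h+\sqrt{1-t}\,W^*,\quad y_t=Y_t(X_t),\quad y_t^*=Y_t(X_t^*).$$
Then $\|y_t-y_t^*\|\le2\delta$, and $V$ is independent of $y_t$.

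Let $\varphi(t)=E\Psi_t(X_t)$. The gradient, Hessian and time derivative of $\Psi_t$ are bounded. So $\varphi$ is continuous on $[0,1]$ and continuously differentiable on $(0,1)$. Apply (1) to $w\mapsto\Psi_t(h+\sqrt{1-t}\,w)$, and use Lemma 7(1) and independence:
$$\varphi'(t)=E\,\partial_t\Psi_t(X_t)-\tfrac12E\,\partial_V^2\Psi_t(X_t^*)=\tfrac12E\bigl[\partial_V^2\Phi_t(y_t)-\partial_V^2\Psi_t(X_t^*)\bigr].\tag{8}$$
Add and subtract $\partial_V^2\Phi_t(y_t^*)$ inside the expectation. By (4) and Lemma 7(2),
$$\operatorname{sgn}(\varepsilon)\,\varphi'(t)\ge\tfrac25\bigl(|\varepsilon|-6\delta\bigr)\,E\,I_{y_t^*}(V).\tag{9}$$

For $\varepsilon=6\delta$, the function $\varphi$ is therefore nondecreasing. By Lemma 7(3),
$$F_W(T+6\delta)=\varphi(0)\le\varphi(1)=\Psi_1(h)\le\Phi_1(h)=F_Z(T).$$
For $\varepsilon=-6\delta$, we have $\varphi(0)=F_W(T-6\delta)$, and both inequalities are reversed. This proves (2).

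For uniform $\mu$, we have $\max_jx_j-T\log d\le S_T(x)\le\max_jx_j$. Taking $T=24\delta$ in (2) gives
$$EM_W-30\delta\log d\le EM_Z,\qquad EM_Z-24\delta\log d\le EM_W.$$
This proves (3). ∎

## 5. Proof of Theorem 2

Keep the notation of Section 4. Take $\mu$ uniform, $T=48\delta$ and $\varepsilon=12\delta=T/4$. Now (9) has a positive margin. By Lemma 7(3) and inequality (3),
$$\varphi(1)-\varphi(0)\le F_Z(T)-F_W(T+\varepsilon)\le EM_Z-EM_W+60\delta\log d\le90\delta\log d.$$
Integrate (9), and use Lemma 6(2) to pass from $y_t^*$ to $y_t$. This gives
$$\int_0^1E\,I_{y_t}(V)\,dt\le C\log d.\tag{10}$$

### 5.1 Recording the value of the maximum

Let $\psi$ be 1-Lipschitz. Let $k(s)=T^{-1}e^{s/T}(1+e^{s/T})^{-2}$ be the logistic density, which is even, and put $\bar\psi=\psi*k$. Then
$$|\bar\psi-\psi|\le2T,\qquad|\bar\psi'|\le1,\qquad|\bar\psi''|\le1/T.$$
Define $G_t(y)=E\bar\psi(S_T(y+\sqrt tZ))$. Its partial derivatives are
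$$\partial_jG_t(y)=\int\psi'(s)\,q_{j,s}(y)\,ds,\qquad q_{j,s}(y)=E\,q^0_{j,s}(y+\sqrt tZ),\tag{11}$$
where
$$q^0_{j,s}(y)=\pi_j(y)\,k(S_T(y)-s)=\frac{\mu_je^{(y_j-s)/T}}{T\bigl(1+\sum_i\mu_ie^{(y_i-s)/T}\bigr)^2}.$$
Note that $\int q_{j,s}\,ds=p_j$.

The last expression shows that $\log q^0_{j,s}$ is an affine function minus twice a log-sum-exp. So the family $(q^0_{j,s})$, indexed by $\{1,\dots,d\}\times\mathbb R$, satisfies Lemma 6 with $a=3/T$ and $b=\sqrt2/T$. By part (3) of the lemma, so does $(q_{j,s})$.

Write $J_y(v)$ for the Fisher information of $(q_{j,s})$. By (11) and Lemma 6(1),
$$|\partial_u\partial_v^2G_t(y)|\le2\|u\|\,J_y(v).\tag{12}$$
By Lemma 6(2), $J_y(v)$ changes by at most a factor $e^{1/4}$ when $y$ moves by at most $2\delta$.

**Lemma 8.** *For all $y$ and $v$, we have $I_y(v)\le J_y(v)$. For $t>0$,*
$$E_VJ_y(V)\le E_VI_y(V)+\min\bigl(1/t,\ 9\sigma^2/T^2\bigr).$$

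*Proof.* Let $\operatorname{Var}_j$ denote variance under the probability density $s\mapsto q_{j,s}(y)/p_j(y)$. Under this density, $\partial_v\log q_{j,s}$ has mean $\partial_v\ell_j$. Hence
$$J_y(v)=I_y(v)+\sum_jp_j\operatorname{Var}_j(\partial_v\log q_{j,s}),$$
which proves the first claim.

Fix $j$ and put $f(s)=\Sigma^{1/2}\nabla\log q_{j,s}(y)$. Then
$$E_V\operatorname{Var}_j(\partial_V\log q_{j,s})=\sum_i\operatorname{Var}_j(f_i).$$
The $\ell^1$ norm of $\nabla\log q_{j,s}$ is at most $3/T$. So the Euclidean norm of $f$ satisfies $|f|^2\le9\sigma^2/T^2$, which gives one of the two bounds.

For the other, let $H=-\nabla^2\log q_{j,s}(y)\succeq0$. The function
$$z\mapsto e^{|z|^2/2}q_{j,s}(y+\sqrt t\,\Sigma^{1/2}z)=\int e^{z\cdot g}\,q^0_{j,s}(y+\sqrt t\,\Sigma^{1/2}g)\,\phi(g)\,dg$$
is a Laplace transform, so it is log-convex. Hence $\Sigma^{1/2}H\Sigma^{1/2}\preceq t^{-1}\mathrm{Id}$.

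Put $\Lambda(s)=-\log q_{j,s}(y)$. Since $q_{j,s}(y)=q_{j,0}(y-s\mathbf 1)$, we have $\Lambda''=\mathbf 1^{\mathsf T}H\mathbf 1$ and $f'=\Sigma^{1/2}H\mathbf 1$. Therefore
$$|f'|^2\le\|\Sigma^{1/2}H^{1/2}\|_{\rm op}^2\,|H^{1/2}\mathbf 1|^2\le\Lambda''/t.$$
The Brascamp–Lieb inequality [3] states that $\operatorname{Var}(f_i)\le E[(f_i')^2/\Lambda'']$ under a density proportional to $e^{-\Lambda}$ with $\Lambda''>0$. Apply it to $\Lambda+\kappa s^2$, sum over $i$, and let $\kappa\downarrow0$. Since $f$ is bounded, we obtain $\sum_i\operatorname{Var}_j(f_i)\le1/t$. ∎

### 5.2 The perturbed test function

Put $\Theta_t=G_t\circ Y_t$, and write $y=Y_t(x)$. By (11), $\partial_jG_t=p_j\gamma_j$ for a vector $\gamma$ with $\|\gamma\|\le1$. So for every vector $z$,
$$|\nabla G_t\cdot Rz|=|\langle R\gamma,z\rangle_p|\le2\sum_jp_j|z_j|.\tag{13}$$

*The time derivative.* By the heat equation, (6), (13) and Lemma 6(1),
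$$\bigl|\partial_t\Theta_t(x)-\tfrac12E_V\partial_V^2G_t(y)\bigr|\le2\varepsilon\sum_j|\partial_tp_j|\le2\varepsilon\,E_VI_y(V).\tag{14}$$

*The second derivative.* Write $Rv=v-z$, where $z=\varepsilon RBv$. Then
$$\partial_v^2\Theta_t(x)-\partial_v^2G_t(y)=-2\partial_z\partial_vG_t+\partial_z^2G_t+\nabla G_t\cdot\partial_v^2Y.$$
Since $\varepsilon>0$, the matrix $R$ is a contraction for $|\cdot|_p$. Thus $|z|_p^2\le\varepsilon^2I_y(v)$ and $I_y(Rv)\le I_y(v)$. We bound the three terms in turn.

- By (11) and Cauchy–Schwarz, $|\partial_z\partial_vG_t|\le|z|_pJ_y(v)^{1/2}\le\varepsilon J_y(v)$.
- We have $\partial_z^2G_t=E[\bar\psi''\,(\pi\cdot z)^2+\bar\psi'\operatorname{Var}_\pi(z)/T]$. So $|\partial_z^2G_t|\le|z|_p^2/T\le\varepsilon I_y(v)$.
- By (6), (13) and Lemma 6(1), $|\nabla G_t\cdot\partial_v^2Y|\le2\varepsilon I_y(Rv)\le2\varepsilon I_y(v)$.

Together these give
$$|\partial_v^2\Theta_t(x)-\partial_v^2G_t(y)|\le5\varepsilon J_y(v).\tag{15}$$

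Let $\chi(t)=E\Theta_t(X_t)$. The gradient, Hessian and time derivative of $\Theta_t$ are bounded. As in (8),
$$\chi'(t)=E\,\partial_t\Theta_t(X_t)-\tfrac12E\,\partial_V^2\Theta_t(X_t^*).$$
Use (14) at $X_t$, (15) at $X_t^*$, and (12) along the segment from $y_t$ to $y_t^*$. Since $J$ is comparable at all points of this segment,
$$|\chi'(t)|\le C\delta\,EJ_{y_t}(V).$$
As $V$ is independent of $y_t$, Lemma 8 and (10) yield
$$|\chi(1)-\chi(0)|\le C\delta\bigl(\log d+\log(2+\sigma/\delta)\bigr).$$

*The endpoints.* By Lemma 7(3), $\Theta_0=\bar\psi\circ S_{T+\varepsilon}$. Hence $|\chi(0)-E\psi(M_W)|\le C\delta\log(2d)$.

At $t=1$, (6) and (13) show that for every value of $\varepsilon$ in $[0,T/4]$,
$$|\partial_\varepsilon\Theta_1|\le2\sum_jp_j|\log(dp_j)|\le4\log d.$$
So $|\chi(1)-G_1(h)|\le C\delta\log d$. Finally, $|G_1(h)-E\psi(M_Z)|\le C\delta\log(2d)$.

Combining these bounds and taking the supremum over $\psi$ proves Theorem 2. ∎

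## 6. Proofs of the corollaries

**Corollary 3.** Put $L=\log2d$ and $\beta=\sum_iE\|\xi_i\|^p$, which we may assume is finite and positive. Let $r=(\beta/L)^{1/p}$.

Write $W=W'+W''$, where $W'$ is the centered sum of the vectors $\xi_i1\{\|\xi_i\|\le r\}$. Let $(Z',Z'')$ be centered Gaussian with the covariance of $(W',W'')$, so that $Z'+Z''$ has the law of $Z$.

Theorem 1 with $\delta=2r$ gives $|EM_{W'}-EM_{Z'}|\le60rL$. Also,
$$E\|W''\|\le2\beta r^{1-p}=2rL.$$
Each coordinate of $Z''$ has variance at most $\beta r^{2-p}=r^2L$, so $E\|Z''\|\le\sqrt2\,rL$. The three bounds add up to at most $64rL$. ∎

**Corollary 4.** Take an $L^2(P)$ net of $\mathcal F$ of radius $r=n^{-1/2}$, of cardinality $d\le(2A/r)^\nu$. Theorem 2, with $\delta=n^{-1/2}$ and $\sigma\le1$, gives the claimed bound for the maxima over the net.

It remains to bound the discretization error. Let $\mathcal D$ be the class of differences $f-f'$ of members of $\mathcal F$ with $\|f-f'\|_{L^2(P)}\le r$. It has envelope 1, and its covering numbers at radius $u$ are at most $(CA/u)^{2\nu}$. The maximal inequality for VC-type classes [7, Corollary 5.1] gives
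$$E\sup_{\mathcal D}|\mathbb G_n|\le C\Bigl(r\sqrt{\nu\log(A/r)}+\frac{\nu\log(A/r)}{\sqrt n}\Bigr).$$
Dudley's entropy bound gives $E\sup_{\mathcal D}|\mathbb G|\le Cr\sqrt{\nu\log(A/r)}$. Both are at most $C\nu\log(An)/\sqrt n$. ∎

**Corollary 5.** Index the coordinates by $\tau\in\{\pm1\}^N$, so that $\log d=N\log2$. Let $h+W$ be the vector of objective values, with mean $h$.

(b) A clause is violated by $\tau$ with probability $2^{-K}$. It is violated by both $\tau$ and $\tau'$ with probability $4^{-K}(1+\rho)^K$. Thus $h_\tau=\alpha N(1-2^{-K})$, and $Z$ has the law of $2^{-K}\sqrt\alpha\,\mathcal H_K$. Apply (3) with $\delta=1$, and note that $30\log2<21$.

(a) By Section 2, (3) applies with $\delta=1$ in the first model and $\delta=6$ in the second. So it suffices to show that
$$EM_Z/N\to c/4+\mathsf P_*\sqrt c/2.$$
Write $\bar\tau=N^{-1}\sum_a\tau_a$. In both models, $h_\tau=\frac{cN}4(1-\bar\tau^2)+O(1)$.

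In the first model, the covariance is $\frac{cN}8(\rho^2-\bar\tau^2\bar\tau'^2)+O(1)$. In the second, we match $n=cN$ half-edges, each carrying the spin of its vertex, and
$$V_\tau=-\frac{(\tau_i-\tau_l)(\tau_j-\tau_k)}{2\sqrt{2\lambda}}.$$
The law of $(i,j,k,l)$ is within $O(1/n)$ in total variation of four independent samples. So the covariance is $EV_\tau V_{\tau'}=\frac{cN}8(\rho-\bar\tau\bar\tau')^2+O(1)$.

Up to $O(1)$, these are the covariances of $\frac{\sqrt c}2\tilde{\mathcal H}$, where respectively
$$\tilde{\mathcal H}(\tau)=\mathcal H(\tau)-\bar\tau^2\mathcal H(\mathbf 1)\qquad\text{or}\qquad\tilde{\mathcal H}(\tau)=\mathcal H(\tau-\bar\tau\mathbf 1).$$
Changing the covariances of a Gaussian vector by at most $\kappa$ changes its expected maximum by at most $2\sqrt{\kappa\log d}$ [6]. Hence
$$EM_Z=E\max_\tau\Bigl[\frac{cN}4(1-\bar\tau^2)+\frac{\sqrt c}2\tilde{\mathcal H}(\tau)\Bigr]+O(\sqrt N).\tag{16}$$

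In both cases, $\tilde{\mathcal H}$ is obtained from $\mathcal H$ by applying an orthogonal projection to the Gaussian matrix $g$. It is therefore a conditional expectation of $\mathcal H$, and Jensen's inequality gives $E\max\tilde{\mathcal H}\le E\max\mathcal H$. This is the required upper bound.

For the lower bound, evaluate the bracket in (16) at a maximizer $\tau$ of $\mathcal H$, with its global sign chosen at random. The law of $g$ is invariant under $g_{ab}\mapsto s_as_bg_{ab}$ for $s\in\{\pm1\}^N$. So $\tau$ is uniform on the cube, and $E\bar\tau^2=1/N$. In both cases,
$$|\mathcal H(\tau)-\tilde{\mathcal H}(\tau)|\le\sqrt{2N}\,\|g\|_{\rm op}\,|\bar\tau|.$$
Since $E\|g\|_{\rm op}^2\le CN$, the right side has expectation $O(\sqrt N)$ by Cauchy–Schwarz. Therefore
$$EM_Z=\frac{cN}4+\frac{\sqrt c}2E\max\mathcal H+o(N),$$
as required. ∎

## References

1. P. M. Aronow, P. Lopatto. Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067.
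2. J. Beck. Lower bounds on the approximation of the multivariate empirical process. *Z. Wahrsch. Verw. Gebiete* 70 (1985).
3. H. J. Brascamp, E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22 (1976).
4. P. Carmona, Y. Hu. Universality in Sherrington–Kirkpatrick's spin glass model. *Ann. Inst. H. Poincaré Probab. Statist.* 42 (2006).
5. S. Chatterjee. A simple invariance theorem. arXiv:math/0508213.
6. S. Chatterjee. An error bound in the Sudakov–Fernique inequality. arXiv:math/0510424.
7. V. Chernozhukov, D. Chetverikov, K. Kato. Gaussian approximation of suprema of empirical processes. *Ann. Statist.* 42 (2014).
8. V. Chernozhukov, D. Chetverikov, K. Kato. Central limit theorems and bootstrap in high dimensions. *Ann. Probab.* 45 (2017).
9. V. Chernozhukov, D. Chetverikov, K. Kato, Y. Koike. Improved central limit theorem and bootstrap approximations in high dimensions. *Ann. Statist.* 50 (2022).
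10. V. Chernozhukov, D. Chetverikov, K. Kato, Y. Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.
11. V. Chernozhukov, D. Chetverikov, Y. Koike. Nearly optimal central limit theorem and bootstrap approximations in high dimensions. *Ann. Appl. Probab.* 33 (2023).
12. A. Dembo, A. Montanari, S. Sen. Extremal cuts of sparse random graphs. *Ann. Probab.* 45 (2017).
13. C. Döbler. Distributional transformations without orthogonality relations. *J. Theoret. Probab.* 30 (2017).
14. X. Fang, Y. Koike. High-dimensional central limit theorems by Stein's method. *Ann. Appl. Probab.* 31 (2021).
15. X. Fang, Y. Koike, S.-H. Liu, Y.-K. Zhao. High-dimensional central limit theorems by Stein's method in the degenerate case. arXiv:2305.17365.
16. Z. Gao, W. Zhang. Cubic-root Gaussian approximation under unrestricted covariance. arXiv:2608.30221.
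17. S. Ghosh. $L^p$ bounds for a central limit theorem with involutions. Preprint (2009).
18. L. Goldstein. Berry–Esseen bounds for combinatorial central limit theorems and pattern occurrences, using zero and size biasing. *J. Appl. Probab.* 42 (2005).
19. L. Goldstein. Bounds on the constant in the mean central limit theorem. *Ann. Probab.* 38 (2010).
20. L. Goldstein, G. Reinert. Stein's method and the zero bias transformation with application to simple random sampling. *Ann. Appl. Probab.* 7 (1997).
21. J. Komlós, P. Major, G. Tusnády. An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* 32 (1975).
22. M. E. Lopes, R. Masini. High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.
23. D. Panchenko. On the $K$-sat model with large number of clauses. *Random Structures Algorithms* 52 (2018).
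24. A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34 (1973).
25. M. Talagrand. Gaussian averages, Bernoulli averages, and Gibbs' measures. *Random Structures Algorithms* 21 (2002).
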